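# Zariski dense discrete subgroups of $\mathrm{SL}_n(\mathbb R)$ are lattices or nearly tempered

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quint's growth gap states that a discrete subgroup $\Gamma<\mathrm{SL}_n(\mathbb R)$ of infinite covolume satisfies $\psi_\Gamma\le 2\rho-\Theta$. Frączyk and Oh asked whether this can be improved by assuming only that $\Gamma$ is Zariski dense. We show that it can for every $n\ge4$: in fact $\psi_\Gamma\le\rho+\Theta\le(1+2/n)\rho$. The factor is optimal up to $O(1/n)$. The proof extends the smearing method of Edwards and Oh to eigenfunctions that are not square-integrable.

## 1. Introduction

Let $G=\mathrm{SL}_n(\mathbb R)$ and $K=\mathrm{SO}(n)$. Identify $\mathfrak a=\{v\in\mathbb R^n:\sum v_i=0\}$ with its dual by the standard inner product, and let $\mathfrak a^+$ be the cone of non-increasing vectors. Let $\mu(g)\in\mathfrak a^+$ be the vector of logarithms of the singular values of $g$. Give $G/K$ the metric with $d(K,gK)=\|\mu(g)\|$. Put
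$$\rho^{(d)}=\left(\tfrac{d-1}2,\tfrac{d-3}2,\dots,-\tfrac{d-1}2\right),\qquad \rho=\rho^{(n)},\qquad \Theta(v)=\tfrac12\sum_{i\le n/2}(v_i-v_{n+1-i}).$$
For a discrete subgroup $\Gamma$, Quint's growth indicator $\psi_\Gamma(v)$ is the exponential growth rate of $\mu(\Gamma)$ in the direction $v$. Lattices have $\psi_\Gamma=2\rho$. The representation $\pi$ of $G$ on $L^2(\Gamma\backslash G)$ is tempered if and only if $\psi_\Gamma\le\rho$ [EO, LWW].

### Previous results

Suppose $n\ge3$ and $\Gamma$ is not a lattice.

- Quint [Q], using Oh's quantitative property (T) [Oh], proved $\psi_\Gamma\le2\rho-\Theta$; see also [LO, Theorem 7.1]. The underlying spectral bound is attained by $\mathrm{SL}_{n-1}(\mathbb Z)\ltimes\mathbb Z^{n-1}$.
- Better bounds are known under geometric hypotheses. One has $\psi_\Gamma\le\rho$ for Hitchin groups (see [EO]), for Borel Anosov groups when $n\ge4$ [LWW], and when the limit cone avoids certain faces of $\mathfrak a^+$ [W].
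- For general Zariski dense $\Gamma$, there is no finite Bowen–Margulis–Sullivan measure [FL] and no positive $L^2$ Laplace eigenfunction [EFLO]. These results do not lower the growth bound.

Frączyk and Oh [FO, §1] showed that Zariski dense subgroups of $\mathrm{SO}(n,2)$ come arbitrarily close to the growth gap of that group. They asked whether Zariski density alone improves the gap in other groups, for example in $\mathrm{SL}_n(\mathbb R)$, $n\ge3$. To my knowledge, Quint's bound was the best available even for thin subgroups of $\mathrm{SL}_n(\mathbb Z)$.

### The new result

**Theorem 1.** *Let $n\ge4$, and let $\Gamma<\mathrm{SL}_n(\mathbb R)$ be discrete, Zariski dense and not a lattice. Then:*

1. *On $\mathfrak a^+$ we have $\psi_\Gamma\le\rho+\Theta\le\left(1+\frac1{\lceil n/2\rceil}\right)\rho$.*
2. *The number of $\gamma\in\Gamma$ with $\|\gamma\|\le T$ is $O(T^{n^2/2})$.*
3. *For $K$-invariant $f,f'\in L^2(\Gamma\backslash G)$, with $\Xi$ the Harish-Chandra function,*
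$$|\langle\pi(g)f,f'\rangle|\le e^{\Theta(\mu(g))}\,\Xi(g)\,\|f\|\|f'\|.$$
4. *The bottom of the Laplace spectrum of $\Gamma\backslash G/K$ is at least $\|\rho\|^2-\|\Theta\|^2$.*

The group $\Gamma$ may have torsion and may be infinitely generated. The bounds compare as follows.

| | Lattices | Previous bound | Theorem 1 |
|---|---|---|---|
| $c$ in $\psi_\Gamma\le c\rho$ | $2$ | $2-\frac1{n-1}$ | $1+\frac1{\lceil n/2\rceil}$ |
| Growth exponent in norm balls | $n^2-n$ | $n^2-\frac32n$ | $\frac12n^2$ |
| $p$ such that $\pi$ is almost $L^p$ | $\infty$ | $2(n-1)$ | $2+\frac2{\lceil n/2\rceil-1}$ |

No constant $c<1-\frac1{n-1}$ is possible (§7). Theorem 1 answers the question of Frączyk and Oh for every $n\ge4$. For $n=3$ one has $\rho+\Theta=2\rho-\Theta$, and I do not settle that case.

### Method

Edwards and Oh [EO] attach a conformal measure to a positive eigenfunction $E$. They then bound the mass of the associated Bowen–Margulis–Sullivan (BMS) measure by $\int E^2$, using a higher rank form of the Sullivan–Thurston smearing argument. A finite BMS measure is a strong constraint in higher rank.

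We take $E$ at the bottom of the spectrum, with spectral parameter $\lambda\in\mathfrak a^+$, and prove $\lambda_1\le\frac12$. Since $E$ is not square-integrable, we smear against a probability measure obtained from $E^2dx$ by a limit at infinity. If $\lambda_1>\frac12$, this shows that the *edge*
$$\mathcal E=\{\zeta:\max_i\operatorname{Re}\zeta_i\ge\lambda_1\}$$
carries positive spectral measure in $L^2(\Gamma\backslash G)$ (§6). On the other hand, spectral mass on $\mathcal E$ makes the BMS measure of $\Gamma$ positively recurrent along one singular direction, which forces $\Gamma$ to be a lattice (§§4–5).

Proposition 5 extends the rigidity phenomenon of Frączyk–Lee [FL]. It replaces their high entropy method by a Hopf argument with holonomy in the style of Brin [Br]. Section 6 is modelled on the projective factor theorem of Nevo–Zimmer [NZ] and its use at infinity by Frączyk–Gelander [FG].

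## 2. Standard facts

The facts in this section hold for all $n\ge2$. For (S1)–(S3), see [GV].

Let $A=\exp\mathfrak a$. Let $P$ be the upper triangular subgroup, and let $N,\bar N$ be the upper and lower unipotent subgroups. Let $\mathcal F=G/P$ be the flag variety. Define $H(g)\in\mathfrak a$ by $g\in Ke^{H(g)}N$, and define the Iwasawa cocycle by $\sigma(g,kP)=H(gk)$.

**(S1) Spherical functions.** For $\zeta\in\mathfrak a_{\mathbb C}$ put
$$\phi_\zeta(g)=\int_Ke^{-(\rho+\zeta)(H(g^{-1}k))}\,dk.$$
Two parameters give the same function exactly when they differ by a permutation, and we identify such parameters. We have $\phi_\zeta(g^{-1})=\phi_{-\zeta}(g)$ and $-\Delta\phi_\zeta=(\|\rho\|^2-\sum\zeta_i^2)\phi_\zeta$. Also $\phi_\rho=1$, $\phi_0=\Xi$, and $\phi_\lambda(g)\le e^{\lambda(\mu(g))}\Xi(g)$ for $\lambda\in\mathfrak a^+$. Call $\zeta$ *unitary* if $\phi_\zeta$ is positive definite.

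**(S2) Spectral measures.** In a unitary representation $\varpi$, let $T_g=\int_K\varpi(kg)\,dk$, acting on $K$-fixed vectors. These operators commute. Each $K$-fixed vector $f$ has a unique spectral measure $\mathsf s_f$ on the unitary parameters, with
$$\langle\varpi(g)f,f\rangle=\int\phi_\zeta(g)\,d\mathsf s_f,\qquad\|T_gf\|^2=\int|\phi_\zeta(g)|^2\,d\mathsf s_f.$$
Let $\Sigma$ be the support of the corresponding projection-valued measure for $\pi=L^2(\Gamma\backslash G)$. Among bi-$K$-invariant positive definite functions, the property of having spectral measure supported in $\Sigma$ is preserved by locally uniform limits.

**(S3) Induction.** Let $Q=MU$ be a block upper triangular subgroup, with block diagonal part $M$ and unipotent radical $U$. Put $K_M=K\cap M$ and $\delta(q)=|\det\operatorname{Ad}(q)|_{\mathfrak u}|$, and write $\delta(e^v)=e^{2\rho_Q(v)}$.

For a unitary representation $\tau$ of $Q$, the $K$-fixed vectors of $\operatorname{Ind}_Q^G\tau$ are the functions
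$$f_w(qk)=\delta(q)^{1/2}\tau(q)w,\qquad w\text{ fixed by }K_M.$$
Suppose $\tau$ is trivial on $U$. Then $T_g$ acts on $w$ as a weighted average of the analogous commuting operators $T^M_m$ of $M$. The spectral measure of $f_w$ is that of $w$, with parameters of $M$ regarded as parameters of $G$.

**(S4) Unitary parameters.** By Vogan's classification [V], every irreducible spherical unitary representation of $\mathrm{GL}_n(\mathbb R)$ is induced from unitary characters and Stein complementary series. Thus the coordinates of a unitary parameter can be partitioned into sets of the following two kinds, where $t\in\mathbb R$ and $0<\alpha<\frac12$:

- *strings* $\rho^{(d)}+it$;
- *double strings* $(\rho^{(d)}+it+\alpha,\ \rho^{(d)}+it-\alpha)$.

**(S5) Positive eigenfunctions** ([Fu, Ka]; see [EO, §3]). A *positive joint eigenfunction* is a positive continuous right $K$-invariant function $E$ on $G$ such that
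$$\int_KE(xkg)\,dk=\phi(g)E(x)$$
for some function $\phi$. Then $\phi=\phi_\lambda$ for a unique $\lambda\in\mathfrak a^+$. With $\psi=\rho+\lambda$, there is a unique finite measure $\nu$ on $\mathcal F$ such that
$$E(g)=\int_{\mathcal F}e^{-\psi(\sigma(g^{-1},\xi))}\,d\nu(\xi).$$

Let $Z_\lambda$ be the space of these functions with parameter $\lambda$ and $E(1)=1$. It is homeomorphic to the compact space of probability measures on $\mathcal F$. The group $G$ acts on it from the right by $(E\cdot h)(g)=E(hg)/E(h)$. The cocycle identity gives
$$\nu_{E\cdot h}=E(h)^{-1}\,(h^{-1})_*\big(e^{-\psi(\sigma(h^{-1},\cdot))}\nu_E\big).\tag{1}$$

## 3. The ground state and its limit at infinity

A **system** with parameter $\lambda$ consists of:

- a locally compact second countable right $G$-space $X$;
- a continuous equivariant map $x\mapsto E_x\in Z_\lambda$;
- a nonzero Radon measure $\beta$ on $X$ such that, for all $h\in G$ and $F\in C_c(X)$,
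$$\int F(xh)\,E_x(h)^2\,d\beta(x)=\int F\,d\beta.\tag{2}$$

Write $\nu_x$ for the measure representing $E_x$. The system is **finite** if $X$ is compact and $\beta$ is a probability measure. It is **nondegenerate** if $\operatorname{supp}\nu_x$ is Zariski dense in $\mathcal F$ for $\beta$-almost every $x$.

By (2), $\beta$ is $K$-invariant. Also, for each real $t$,
$$\pi_t(h)F(x)=E_x(h)^{1+it}F(xh)$$
is a unitary representation on $L^2(\beta)$. Call $\lambda$ *symmetric* if $\lambda_i=-\lambda_{n+1-i}$ for all $i$.

**Lemma 2.**

1. *In a finite system, $\langle\pi_0(g)\mathbf 1,\mathbf 1\rangle=\phi_\lambda(g)$. In particular, $\lambda$ is unitary and symmetric.*
2. *In any system with symmetric $\lambda$, the operators $T_g$ of $\pi_0$ satisfy $\|T_g\|\le\phi_\lambda(g)$.*
3. *In a finite ergodic system, every $K$-fixed $F\in L^2(\beta)$ with $T_gF=\phi_\lambda(g)F$ for all $g$ is constant.*

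*Proof.* We have $T_g\mathbf 1=\phi_\lambda(g)\mathbf 1$. A real positive definite function is invariant under inversion, so (S1) gives the first claim.

Let $\lambda$ be symmetric and let $F$ be $K$-fixed. Averaging over $K$, and using (2) with $E_{xg}(g^{-1})=E_x(g)^{-1}$, gives
$$\int E_x(g)|F(x)|^2d\beta=\int E_x(g)|F(xg)|^2d\beta=\phi_\lambda(g)\|F\|^2.$$
The second claim follows by Cauchy–Schwarz. For $F$ as in the third claim, the same identities give $\int E_x(g)|F(xg)-F(x)|^2d\beta=0$. So $F$ is $G$-invariant. ∎

From now on $\Gamma$ is as in Theorem 1, and $\ell$ is the bottom of the spectrum of $-\Delta$ on $\Gamma\backslash G/K$. For a finite system put
$$\varphi_\beta(g)=\langle\pi_1(g)\mathbf 1,\mathbf 1\rangle=\int E_x(g)^{1+i}\,d\beta(x).$$

**Proposition 3.** *There is a left $\Gamma$-invariant $E\in Z_\lambda$ with $\ell=\|\rho\|^2-\|\lambda\|^2$. For this $\lambda$, there is a finite system $(Z_\lambda,\beta)$ such that $\varphi_\beta$ has spectral measure supported in $\Sigma$.*

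*Proof.* There is a positive $\Gamma$-invariant solution of $-\Delta E=\ell E$ on $G/K$ [Su, Theorem 2.1]. Torsion causes no difficulty. One applies the resolvents $(-\Delta-t_j)^{-1}$, with $t_j\uparrow\ell$, to nonnegative bump functions whose supports leave every compact set. One then normalizes at the base point and takes a limit using Harnack's inequality.

The positive solutions with $E(1)=1$ form a compact convex set. Let $E$ be an extreme point. For each $g$, the function $x\mapsto\int_KE(xkg)\,dk$ is another positive solution, and by Harnack's inequality it is bounded by a multiple of $E$. By extremality it is proportional to $E$. So $E\in Z_\lambda$ for some $\lambda$, and $\ell=\|\rho\|^2-\|\lambda\|^2$.

For $x\in\Gamma\backslash G$ put $E_x(g)=E(xg)/E(x)$. For real $f\in C_c^\infty(\Gamma\backslash G)^K$, integration by parts gives
$$\int|\nabla(fE)|^2-\ell\int f^2E^2=\int|\nabla f|^2E^2.$$
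So there are such functions $f_j$ with $\int f_j^2E^2=1$ and $\int|\nabla f_j|^2E^2\to0$. Integrating along geodesic segments and using Harnack's inequality, we obtain
$$\|(f_j(\cdot\,h)-f_j)E\|_2\to0\quad\text{locally uniformly in }h\in G.\tag{3}$$

Let $\beta_j$ be the image of $f_j^2E^2dx$ under $x\mapsto E_x$. Pass to a subsequence converging to a probability measure $\beta$ on $Z_\lambda$. For $F\in C(Z_\lambda)$, (3) gives
$$\int F(z\cdot h)z(h)^2\,d\beta_j(z)=\int F(E_x)f_j(xh^{-1})^2E(x)^2\,dx=\int F\,d\beta_j+o(1).$$
Hence $\beta$ satisfies (2). By (3) again,
$$\langle\pi(g)(f_jE^{1+i}),f_jE^{1+i}\rangle=\int z(g)^{1+i}\,d\beta_j(z)+o(1)\longrightarrow\varphi_\beta(g)$$
locally uniformly. Now apply (S2). ∎

Fix this $E$, its measure $\nu$ and its parameter $\lambda$. By Lemma 2, $\lambda$ is unitary and symmetric.

The space $\Gamma\backslash G$, with the measure $E^2dx$, is itself a system. Its representation $\pi_0$ is equivalent to $\pi$ through multiplication by $E$. It is nondegenerate, because $\operatorname{supp}\nu$ is $\Gamma$-invariant by (1) and $\Gamma$ is Zariski dense.

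## 4. Smearing and a Hopf argument

In this section $(X,\beta)$ is any system for $\mathrm{SL}_n(\mathbb R)$, $n\ge3$, with symmetric parameter.

Let $\xi_0$ be the standard flag and $\eta_0$ the opposite flag. Write $g^+=g\xi_0$ and $g^-=g\eta_0$. The map $g\mapsto(g^+,g^-,H(g))$ is a finite covering of $\mathcal F^{(2)}\times\mathfrak a$, where $\mathcal F^{(2)}$ is the set of transverse pairs of flags. In these coordinates, define a Radon measure on $G$ by
$$d\tilde{\mathsf m}_x(g)=e^{\psi(\sigma(g,\xi_0)+\sigma(g,\eta_0))}\,d\nu_x(g^+)\,d\nu_x(g^-)\,dH.$$
It is right $A$-invariant because $\psi$ is symmetric. By (1),
$$E_x(h)^2\,\tilde{\mathsf m}_{xh}=(h^{-1})_*\tilde{\mathsf m}_x,\tag{4}$$
where $h^{-1}$ acts by left translation.

The next lemma is the smearing argument of [EO, §7], in a form that needs no discrete subgroup.

**Lemma 4 (Smearing).** *There is an $A$-invariant Radon measure $\mathsf m$ on $X$ such that, for all Borel $\Phi\ge0$ on $X\times G$,*
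$$\int_X\int_G\Phi(xg,g^{-1})\,d\tilde{\mathsf m}_x(g)\,d\beta(x)=\int_X\int_G\Phi(x,g)\,dg\,d\mathsf m(x).\tag{5}$$
*It is finite if the system is finite, and nonzero if the system is nondegenerate.*

*Proof.* The left side defines a measure $\Pi$ on $X\times G$. For compact sets $B\subset X$ and $C\subset G$,
$$\Pi(B\times C)\le\beta(BC)\,\sup_x\tilde{\mathsf m}_x(C^{-1})<\infty.$$
By (2) and (4), $\Pi$ is invariant under right translation of the second variable. So $\Pi=\mathsf m\otimes dg$ for a Radon measure $\mathsf m$, which is finite when $X$ is compact.

Since each $\tilde{\mathsf m}_x$ is $A$-invariant, $\Pi$ is invariant under $(x,g)\mapsto(xa,a^{-1}g)$. So $\mathsf m$ is $A$-invariant. Finally, a Zariski dense support contains a transverse pair, and then $\tilde{\mathsf m}_x\ne0$. ∎

By (5), a Borel set $B$ is $\mathsf m$-null exactly when
$$\tilde{\mathsf m}_x\{g:xg\in B\}=0\quad\text{for }\beta\text{-almost every }x.\tag{6}$$
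In particular, $G$-invariant $\beta$-null sets are $\mathsf m$-null. For $X=\Gamma\backslash G$, unfolding (5) with (4) shows that $\mathsf m$ is the usual BMS measure. That is, it is the quotient of the $\Gamma$-invariant measure $\tilde{\mathsf m}$ defined by $\nu$.

**Proposition 5.** *Suppose the system is nondegenerate. Let $0\ne v\in\mathfrak a^+$, and let $S_v$ be the product of the special linear groups of the diagonal blocks on which $v$ is constant. Then every finite measure $m\ll\mathsf m$ that is invariant under $a_t=e^{tv}$ is invariant under $S_v$.*

*Proof.* Let $M$ be the centralizer of $v$. Let $U,\bar U$ be the corresponding upper and lower block unipotent groups.

*Step 1: empirical measures.* Let $\omega^\pm(x)$ be the vague limit of $\frac1T\int_0^T\delta_{xa_{\pm t}}\,dt$, when it exists. Functions in $C_c(X)$ are uniformly continuous under the action. Hence, for $l\in M$, $u\in U$ and $\bar u\in\bar U$,
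$$\omega^+(xlu)=\omega^+(x)l,\qquad\omega^-(xl\bar u)=\omega^-(x)l,\tag{7}$$
and in each equation one side exists exactly when the other does.

Let $X'$ be the set where $\omega^+$ and $\omega^-$ exist and agree. It is $M$-invariant. It is also $\mathsf m$-conull. Indeed, by the ergodic theorems for $\sigma$-finite measures, the forward and backward averages of $F\in C_c(X)$ both converge almost everywhere to the projection of $F$ onto the invariant vectors of $L^2(\mathsf m)$.

*Step 2: holonomies preserve the empirical measure.* Call a transverse pair $(g^+,g^-)$ *good for $x$* if $xg\in X'$. This does not depend on the choice of $g$. By (6), for $\beta$-almost every $x$, almost every transverse pair is good with respect to $\nu_x\otimes\nu_x$. By Fubini's theorem, (1) and (6) again, $\mathsf m$-almost every $x$ has the following properties:

- $(\xi_0,\eta_0)$ is good;
- for $\nu_x\otimes\nu_x$-almost every $(\xi,\eta)$, each of $(\xi,\eta_0)$, $(\xi_0,\eta)$ and $(\xi,\eta)$ is good if it is transverse.

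Fix such an $x$. Put $\omega=\omega^\pm(x)$, and let $\Lambda$ be the stabilizer of $\omega$ in $M$. It is a closed subgroup.

Pull $\nu_x$ back to measures $\nu_x^+$ on $\bar N$ and $\nu_x^-$ on $N$ by the open embeddings $\bar h\mapsto\bar h\xi_0$ and $h\mapsto h\eta_0$. Define $\bar u\in\bar U$ and $u\in U$ by $\bar h\in\bar uM$ and $h\in uM$.

For almost every $\bar h$ the pair $(\bar h\xi_0,\eta_0)$ is good, so $x\bar u\in X'$. Thus $\omega^+(x\bar u)=\omega^-(x\bar u)=\omega$. Likewise $\omega^-(xu)=\omega$ for almost every $h$.

Suppose in addition that $(\bar h\xi_0,h\eta_0)=(g^+,g^-)$ is transverse and good. Then $g=\bar ul_1u_1=ul_2\bar u_2$ with $l_1,l_2\in M$, $u_1\in U$ and $\bar u_2\in\bar U$. By (7),
$$\omega l_1=\omega^+(xg)=\omega^-(xg)=\omega l_2.$$
Let $c(u,\bar u)$ be the $M$-component of $u^{-1}\bar u\in\bar UMU$. This is a rational map, regular at $(1,1)$ with value $1$. In the situation above it equals $l_2l_1^{-1}$. Therefore
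$$c(u,\bar u)\in\Lambda\quad\text{for almost every transverse }(\bar h,h).\tag{8}$$

*Step 3: small holonomies are Zariski dense.* For $u$ in $U$ or $\bar U$, put $|u|=\max_{v_i\ne v_j}|u_{ij}|^{1/|v_i-v_j|}$. Let $R_D(x)$ be the infimum of those $R$ for which no nonzero polynomial of degree at most $D$ on $\bar N$ vanishes $\nu_x^+$-almost everywhere on $\{\bar h:|\bar u|<R\}$.

This space of polynomials is finite-dimensional, so nondegeneracy gives $R_D<\infty$ almost everywhere. By (1), $R_D(xa_t)=e^tR_D(x)$. Since $m$ is finite and invariant, $R_D=0$ $m$-almost everywhere, for every $D$. The same argument applies to $\nu_x^-$.

Hence, for $m$-almost every $x$ and every $\varepsilon>0$, no nonzero polynomial on $\bar N\times N$ vanishes almost everywhere on $\{|\bar u|,|u|<\varepsilon\}$. Transversality is a nonempty Zariski open condition. So the pairs with $|\bar u|,|u|<\varepsilon$ that satisfy (8) are Zariski dense.

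For small $\varepsilon$, their holonomies lie in the identity component $\Lambda^\circ$. Thus the Zariski closure $L$ of $\Lambda^\circ$ contains every value of $c$.

*Step 4: conclusion.* Let $e_{ij}$ denote the matrix units. Take $i\ne j$ in the same block and $k$ in another block.

- If the block of $k$ comes later, then $u^{-1}=1+se_{ik}$ and $\bar u=1+te_{kj}$ give $c=1+st\,e_{ij}$.
- If it comes earlier, then $u^{-1}=1+se_{kj}$ and $\bar u=1+te_{ik}$ give $c=1-st\,e_{ij}$.

So $L\supset S_v$. By Chevalley's theorem [Bo, Corollary 7.9], $[\operatorname{Lie}L,\operatorname{Lie}L]\subset\operatorname{Lie}\Lambda$. Since $S_v$ is connected and semisimple, $S_v\subset\Lambda$.

Thus $\omega^+(x)$ is $S_v$-invariant for $m$-almost every $x$. So is $m=\int\omega^+(x)\,dm(x)$. ∎

Put $g_t=\operatorname{diag}(e^t,1,\dots,1,e^{-t})$.

**Corollary 6.**

1. *A finite nondegenerate system for $\mathrm{SL}_n(\mathbb R)$, $n\ge3$, has parameter $\rho$, and $E_x\equiv1$ on $\operatorname{supp}\beta$.*
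2. *Let $\Gamma$ be as in Theorem 1 and let $\mathsf m$ be its BMS measure. For every bounded compactly supported $\chi\ge0$ on $\Gamma\backslash G$,*
$$\lim_{T\to\infty}\frac1T\int_0^T\int\chi(x)\chi(xg_t)\,d\mathsf m(x)\,dt=0.$$

*Proof.* (1) By Lemma 4, we may normalize $\mathsf m$ to be an $A$-invariant probability measure. By Proposition 5 it is invariant under the upper left and lower right copies of $\mathrm{SL}_{n-1}(\mathbb R)$. These generate $G$.

Hence $g\mapsto\int\log E_x(g)\,d\mathsf m$ is a homomorphism $G\to\mathbb R$, so it vanishes. By Jensen's inequality,
$$\log\phi_\lambda(g)=\int\log\Big(\int_KE_x(kg)\,dk\Big)d\mathsf m(x)\ge0.$$
But $\phi_\lambda(g)=\langle\pi_0(g)\mathbf 1,\mathbf 1\rangle\le1$. So $\phi_\lambda=1$ and $\pi_0(g)\mathbf 1=\mathbf 1$ for all $g$.

(2) Let $\bar\chi$ be the projection of $\chi$ onto the $g_t$-invariant vectors of $L^2(\mathsf m)$. By the mean ergodic theorem, the limit equals $\|\bar\chi\|^2$. The function $\bar\chi$ is nonnegative, and it is integrable by Fatou's lemma.

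By Proposition 5, the finite measure $m=\bar\chi\,\mathsf m$ is invariant under the middle block $\mathrm{SL}_{n-2}(\mathbb R)$. Since $n\ge4$, it is then invariant under $e^{tv}$ for $v=(1,1,0,\dots,0,-1,-1)$. By Proposition 5 again, it is invariant under the two corner copies of $\mathrm{SL}_2(\mathbb R)$. These three subgroups generate $G$. As $\Gamma$ is not a lattice, $m=0$. ∎

## 5. The edge carries no spectral mass

We return to $X=\Gamma\backslash G$, with $\psi=\rho+\lambda$.

**Lemma 7.** *For every $R>0$ there is a bounded compactly supported $\chi\ge0$ on $\Gamma\backslash G$ such that, for all $v\in\mathfrak a^+$,*
$$\#\{\gamma\in\Gamma:\|\mu(\gamma)-v\|\le R\}\le e^{\psi(v)}\int\chi(x)\chi(xe^v)\,d\mathsf m(x).\tag{9}$$
*For every $f\in C_c(\Gamma\backslash G)$ there is such a $\chi$ with*
$$|\langle\pi(e^v)f,f\rangle|\le e^{(\lambda-\rho)(v)}\int\chi(x)\chi(xe^v)\,d\mathsf m(x).\tag{10}$$

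*Proof.* For a flag $\xi$, let $\xi_k\in\bigwedge^k\mathbb R^n$ be a unit vector representing its $k$-plane. Put
$$D_g(\xi,\eta)=\prod_{k=1}^{n-1}\frac{|g\xi_k\wedge\eta_{n-k}|}{\|\bigwedge^kg\|}.$$
Each factor is at most $1$, and $D_1(\xi,\eta)>0$ exactly when $\xi$ and $\eta$ are transverse.

Let $B_k$ be arbitrary operators of norm one on $\bigwedge^k\mathbb R^n$. The function $\prod_k|B_k\xi_k\wedge\eta_{n-k}|$ vanishes only on a proper subvariety of $\mathcal F\times\mathcal F$. So its integral against $\nu\otimes\nu$ is positive. By compactness of the set of tuples $(B_k)$, there is $\varepsilon>0$ such that
$$\Omega_\gamma=\{D_\gamma\ge\varepsilon\}\quad\text{satisfies}\quad(\nu\otimes\nu)(\Omega_\gamma)\ge\varepsilon\quad\text{for all }\gamma\in\Gamma.$$

We have $\gamma\xi_k\wedge\eta_{n-k}=\xi_k\wedge\gamma^{-1}\eta_{n-k}$ and $\|\bigwedge^k\gamma\|=\|\bigwedge^{n-k}\gamma^{-1}\|$. So for $(\xi,\eta)\in\Omega_\gamma$,
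$$D_1(\gamma\xi,\eta)\ge\varepsilon,\qquad D_1(\xi,\gamma^{-1}\eta)\ge\varepsilon,\qquad\sigma(\gamma,\xi)=\mu(\gamma)+O(1).$$

Let $Y_\gamma=\{g:(\gamma^{-1}g^+,g^-)\in\Omega_\gamma,\ \|H(g)\|\le1\}$, and suppose $\|\mu(\gamma)-v\|\le R$. For $g\in Y_\gamma$,
$$H(\gamma^{-1}ge^v)=H(g)-\sigma(\gamma,\gamma^{-1}g^+)+v=O_R(1).$$
Hence $g$ and $\gamma^{-1}ge^v$ lie in a compact set $B\subset G$ that is independent of $\gamma$ and $v$. By (1),
$$\tilde{\mathsf m}(Y_\gamma)\gg\int_{\Omega_\gamma}e^{-\psi(\sigma(\gamma,\xi))}\,d\nu(\xi)\,d\nu(\eta)\gg_Re^{-\psi(v)}.$$
For $\chi(\Gamma g)=\sum_\gamma1_B(\gamma g)$, unfolding gives
$$\int\chi(x)\chi(xe^v)\,d\mathsf m=\sum_\gamma\tilde{\mathsf m}\{g\in B:\gamma^{-1}ge^v\in B\}.$$
This proves (9), after multiplying $\chi$ by a constant.

For (10), there is a compact set $C$ such that
$$|\langle\pi(e^v)f,f\rangle|\ll\sum_\gamma\operatorname{vol}\{g\in C:\gamma^{-1}ge^v\in C\}.$$
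Only elements with $\mu(\gamma)=v+O(1)$ contribute. Each set in the sum lies in a translate of $C^{-1}C\cap e^vC^{-1}Ce^{-v}$. This intersection consists of bounded matrices whose $(i,j)$ entry is $O(e^{v_i-v_j})$ for $i>j$. Its volume is therefore $O(e^{-2\rho(v)})$. Now apply (9). ∎

Put $b_t=e^{-t/n}\operatorname{diag}(e^t,1,\dots,1)$.

**Lemma 8.** *Let $\zeta\in\mathfrak a_{\mathbb C}$ and $c=\max_j\operatorname{Re}\zeta_j$. Then*
$$\liminf_{\varepsilon\downarrow0}\ \varepsilon\int_0^\infty|\phi_\zeta(b_t)|^2e^{(n-1-2c-\varepsilon)t}\,dt>0.$$

*Proof.* We first show that, for $\operatorname{Re}z>c$,
$$|S^{n-1}|\int_0^\infty\phi_\zeta(b_t)\,e^{(\frac{n-1}2-z)t}(1-e^{-2t})^{\frac n2-1}dt=\prod_{j=1}^n\mathrm B\Big(\frac12,\frac{z-\zeta_j}2\Big),\tag{11}$$
where $\mathrm B$ is the beta function.

The scalar factor in $b_t$ can be ignored, because the coordinates of $\rho+\zeta$ sum to zero. For $g=\operatorname{diag}(e^{-t},1,\dots,1)k$ we have $g^Tg=1-yy^T$. As $k$ ranges over $K$, the vector $y$ is uniformly distributed on the sphere $|y|^2=1-e^{-2t}$. The leading principal minors of $g^Tg$ are
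$$\Delta_j=1-y_1^2-\dots-y_j^2=e^{2(H_1(g)+\dots+H_j(g))}.$$
So, in polar coordinates, the left side of (11) equals
$$\int_{|y|<1}(1-|y|^2)^{\frac z2-\frac{n-1}4-1}\prod_j(\Delta_j/\Delta_{j-1})^{-(\rho_j+\zeta_j)/2}\,dy.$$

Substitute $y_j=x_j\sqrt{\Delta_{j-1}}$, with $x\in(-1,1)^n$. Then $\Delta_j/\Delta_{j-1}=1-x_j^2$ and $dy=\prod_j(1-x_j^2)^{(n-j)/2}dx$. Since $n-j-\rho_j=\frac{n-1}2$, the integral becomes
$$\prod_j\int_{-1}^1(1-x^2)^{\frac{z-\zeta_j}2-1}dx.$$
This proves (11), with absolute convergence.

Choose $j$ with $\operatorname{Re}\zeta_j=c$ and put $z=\zeta_j+\varepsilon$. The function $\mathrm B(\frac12,w)=\sqrt\pi\,\Gamma(w)/\Gamma(w+\frac12)$ has a pole at $0$ and no zero with $\operatorname{Re}w\ge0$. Hence
$$\int_0^\infty|\phi_\zeta(b_t)|\,e^{(\frac{n-1}2-c)t}e^{-\varepsilon t}\,dt\gg\varepsilon^{-1}.$$
Apply Cauchy–Schwarz for the measure $e^{-\varepsilon t}dt$. ∎

**Proposition 9.** *If $\lambda_1>0$, then the spectral projection of $L^2(\Gamma\backslash G)^K$ onto $\mathcal E$ is zero.*

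*Proof.* Let $f\in C_c(\Gamma\backslash G)^K$. Put $\kappa=n-1-2\lambda_1$, which is nonnegative by (S4), and put
$$C(t)=e^{\kappa t}|\langle\pi(g_t)f,f\rangle|.$$
By (10) and Corollary 6(2), $C$ is bounded and its Cesàro means tend to $0$.

Let $\theta\in[0,\pi]$ be the angle between $e_1$ and $ke_1$, for $k\in K$. Its distribution is proportional to $\sin^{n-2}\theta\,d\theta$. The stabilizer of $e_1$ in $K$ commutes with $b_t$. So a $2\times2$ computation gives
$$b_t^{-1}kb_t\in Kg_{t'}K,\qquad\text{where }\sinh t'=\sin\theta\,\sinh t.$$
This relation implies $t'\le t$, $\ e^{t-t'}\le1/\sin\theta$ and $\partial t'/\partial t\ge\sin\theta$. Therefore
$$e^{\kappa t}\|T_{b_t}f\|^2=e^{\kappa t}\int_K\langle\pi(b_t^{-1}kb_t)f,f\rangle\,dk\ll\int_0^\pi C(t')\sin^{2\lambda_1-1}\theta\,d\theta.$$

For each fixed $\theta\in(0,\pi)$,
$$\int_0^TC(t')\,dt\le\frac1{\sin\theta}\int_0^TC(s)\,ds=o(T).$$
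The weight $\sin^{2\lambda_1-1}\theta$ is integrable because $\lambda_1>0$. By dominated convergence, the bounded function $e^{\kappa t}\|T_{b_t}f\|^2$ has Cesàro mean zero. Hence it has Abel mean zero. By (S2), this says
$$\int\Big(\varepsilon\int_0^\infty|\phi_\zeta(b_t)|^2e^{(\kappa-\varepsilon)t}dt\Big)\,d\mathsf s_f(\zeta)\longrightarrow0\qquad(\varepsilon\downarrow0).$$

By Lemma 8, the expression in parentheses has positive lower limit at every $\zeta\in\mathcal E$. Fatou's lemma gives $\mathsf s_f(\mathcal E)=0$. The functions $f$ are dense in $L^2(\Gamma\backslash G)^K$, which proves the claim. ∎

## 6. If $\lambda_1>\frac12$, the edge carries spectral mass

**Proposition 10.** *If $\lambda_1>\frac12$, then $\mathcal E$ contains a nonempty relatively open subset of $\Sigma$.*

*Proof.* We show that the limit system is induced from a parabolic subgroup whose blocks of size at least three act trivially. Passing from $E$ to $E^{1+i}$ then separates these blocks in the spectrum.

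*Step 1: a minimal parabolic subgroup.* For a block upper triangular subgroup $Q$, let $\mathcal B_Q$ be the set of probability measures $\beta$ on $Z_\lambda\times(Q\backslash G)$ such that:

- $\beta$ satisfies (2) for the diagonal action;
- $\varphi_\beta$ has spectral measure supported in $\Sigma$.

This set is compact and convex. By Proposition 3, $\mathcal B_G\ne\emptyset$. Choose $Q=MU$ minimal with $\mathcal B_Q\ne\emptyset$, and let $\beta$ be an extreme point of $\mathcal B_Q$. Normalized restrictions of $\beta$ to invariant sets lie in $\mathcal B_Q$, so $\beta$ is ergodic.

Let $n_1,\dots,n_k$ be the block sizes, and let $S_j=\mathrm{SL}_{n_j}(\mathbb R)$ be the $j$-th block. Let $A_Q$ be the subgroup of $A$ centralizing $M$. Then $M=K_MA_Q\prod_jS_j$.

Since $\beta$ is $K$-invariant, there is a $K_M$-invariant probability measure $\beta_0$ on $Z_\lambda$ such that
$$\int F\,d\beta=\int_K\int F(xk,Qk)\,d\beta_0(x)\,dk.$$
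Apply (2), with $h=q\in Q$, to functions concentrating at the base point of $Q\backslash G$. The Jacobian of $q$ at that point is $\delta(q)$, so
$$\int F(xq)\,E_x(q)^2\delta(q)^{-1}\,d\beta_0(x)=\int F\,d\beta_0.$$
Thus $X_0=\operatorname{supp}\beta_0$ is $Q$-invariant, and
$$\tau_t(q)F(x)=\big(\delta(q)^{-1/2}E_x(q)\big)^{1+it}F(xq)$$
is a unitary representation of $Q$ on $L^2(\beta_0)$.

Send $F\in L^2(\beta)$ to the function $g\mapsto(\pi_t(g)F)(\cdot,Q)$. This identifies
$$\pi_t\cong\operatorname{Ind}_Q^G(\tau_t\otimes\delta^{it/2}),\qquad\mathbf 1\leftrightarrow f_{\mathbf 1}.\tag{12}$$
A $Q$-invariant subset of $X_0$ sweeps out a $G$-invariant set of the same measure. So $\beta_0$ is $Q$-ergodic.

*Step 2: $U$ acts trivially.* The derivatives of functions in $Z_\lambda$ are uniformly bounded on compact sets. So $\mathbf 1$ is a smooth vector for $\tau_0$.

Let $w=\tau_0(a)\mathbf 1$ with $a\in A_Q$. It is a smooth $K_M$-fixed unit vector. By Lemma 2,
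$$\|\pi_0(g)f_w-f_w\|^2\ge2-2\phi_\lambda(g)=\|\pi_0(g)f_{\mathbf 1}-f_{\mathbf 1}\|^2.$$
Consider the energy $\sum_Y\|d\pi_0(Y)f_w\|^2$, where $Y$ runs over an orthonormal basis of the symmetric traceless matrices. Differentiating the inequality shows that this energy is smallest at $a=1$.

By $K$-invariance, the energy can be computed from the derivatives of $f_w$ at the identity. Choose a basis consisting of block diagonal matrices $Y$ and the matrices $(e_{ij}+e_{ji})/\sqrt2$ with $e_{ij}\in\mathfrak u$. The latter equal $\sqrt2\,e_{ij}$ modulo $\operatorname{Lie}K$. Writing $a=\operatorname{diag}(a_1,\dots,a_n)$, the energy is
$$\sum_{Y\text{ block diagonal}}\|(d\tau_0(Y)+d\delta^{1/2}(Y))\mathbf 1\|^2+2\sum_{e_{ij}\in\mathfrak u}(a_j/a_i)^2\,\|d\tau_0(e_{ij})\mathbf 1\|^2.$$
The first sum is independent of $a$. All the ratios $a_j/a_i$ in the second sum can be made arbitrarily small at once. Hence $d\tau_0(e_{ij})\mathbf 1=0$ for all $e_{ij}\in\mathfrak u$.

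So $E_x(u)=1$ for all $x\in X_0$ and $u\in U$. Then $E_x(uq)=E_x(q)E_{xq}(q^{-1}uq)=E_x(q)$ for all $q\in Q$. Since $G=QK$, this means $xu=x$. Thus $U$ acts trivially on $X_0$ and in every $\tau_t$.

*Step 3: each block gives a finite system.* By (S3), the operators $T_m^M$ of $\tau_0$ commute with the operators $T_g$ of $\pi_0$. By Lemma 2(3), each $T_m^M\mathbf 1$ is therefore constant. So $\mathbf 1$ is a joint eigenvector for $M$, with positive eigenvalues.

In particular, $A_Q$ acts on $\mathbf 1$ by a positive unitary character. Thus $\delta(a)^{-1/2}E_x(a)=1$ for $a\in A_Q$ and $x\in X_0$.

It also follows that, for $x\in X_0$, the restriction $E_x|_{S_j}$ is a positive joint eigenfunction on $S_j$. Its parameter $\lambda^{(j)}$ does not depend on $x$. Since $\delta=1$ on $S_j$, the pair $(X_0,\beta_0)$ is a finite system for $S_j$. By (S3) and (12),
$$\lambda\text{ is a permutation of }(\lambda^{(1)},\dots,\lambda^{(k)}).\tag{13}$$

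*Step 4: blocks of size at least three are nondegenerate.* Fix $j$ with $d=n_j\ge3$, and put $S=S_j$. Let $L_x$ be the support of the measure representing $E_x|_S$. It is a subset of the flag variety of $\mathbb R^d$.

We have $L_{xm}=m^{-1}L_x$ for $m\in M$, where $M$ acts through its $j$-th block. For $m\in S$ this is (1). For $m\in K_M$ it follows from $E_{xm}(g)=E_x(mgm^{-1})$. If $m$ commutes with $S$, then
$$E_{xm}(g)=E_x(g)\,E_{xg}(m)/E_x(m)\asymp E_x(g)\qquad(g\in S).$$
By uniqueness in (S5), comparable eigenfunctions have equivalent representing measures. This covers the remaining generators of $M$.

Suppose the system for $S$ is degenerate. By ergodicity, almost no $L_x$ is Zariski dense. Embed the flag variety in $\mathbb P(V)$, where $V=\bigotimes_r\bigwedge^r\mathbb R^d$. For some $D$, the subspace
$$W_x=\operatorname{span}\{w^{\otimes D}:[w]\in L_x\}\subset V^{\otimes D}$$
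is almost surely not $S$-invariant.

Let $\bar M$ be the image of $M$ in $\mathrm{PGL}_d(\mathbb R)$. Its orbits on the Grassmannians of $V^{\otimes D}$ are locally closed. By ergodicity, almost every $W_x$ lies in a single orbit [Z, §§2.1, 3.1]. We obtain an equivariant Borel map
$$p:X_0\to J\backslash\bar M,$$
defined on an invariant conull set. Here $J$ has finite index in a real algebraic group, and $\operatorname{Lie}J\ne\mathfrak{sl}_d$.

We claim that *$J$ has a finite orbit on the Grassmannian of $r$-planes in $\mathbb R^d$, for some $0<r<d$.*

If $J$ has a nontrivial unipotent radical, take the subspace fixed by that radical. So assume that $J$ is reductive. Choose a compact, right $\mathrm{SO}(d)$-invariant set $C\subset\bar M$ so large that the indicator $F$ of $p^{-1}(JC)$ satisfies $\|\mathbf 1-F\|<\frac12$. By Lemma 2 for $S$,
$$\langle\tau_0(g)F,F\rangle\ge\phi_{\lambda^{(j)}}(g)\,(1-2\|\mathbf 1-F\|)>0\qquad\text{for all }g\in S.$$
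So the image of $S$ lies in $C^{-1}JC$. Hence $\mu(J)$ comes within bounded distance of every point of the Weyl chamber of $S$. By the Cartan decomposition of $J$, its real rank is $d-1$.

A proper reductive subalgebra of $\mathfrak{sl}_d(\mathbb R)$ of this real rank is conjugate to a block diagonal subalgebra with at least two blocks. The group $J$ permutes these blocks. This proves the claim.

Let $Q'\subsetneq Q$ be obtained by splitting the $j$-th block into blocks of sizes $r$ and $d-r$. The Grassmannian in the claim is $Q'\backslash Q$. So $p$ yields nonempty finite sets $O_x\subset Q'\backslash Q$ with $O_{xq}=O_xq$ for $q\in Q$. The rule
$$(xg,Qg)\longmapsto O_xg\subset Q'\backslash G$$
is then well defined and $G$-equivariant.

Choose a point according to $\beta$, keep its first coordinate, and replace the second by a uniformly chosen element of this finite set. The resulting measure $\beta'$ on $Z_\lambda\times(Q'\backslash G)$ satisfies (2), by equivariance. It has the same marginal on $Z_\lambda$ as $\beta$, so $\varphi_{\beta'}=\varphi_\beta$. Thus $\beta'\in\mathcal B_{Q'}$, contradicting the minimality of $Q$.

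The system for $S$ is therefore nondegenerate. By Corollary 6(1),
$$\lambda^{(j)}=\rho^{(n_j)}\quad\text{and}\quad E_x|_{S_j}\equiv1\text{ on }X_0,\qquad\text{whenever }n_j\ge3.\tag{14}$$

*Step 5: twisting isolates a string.* For a block of size two, $\lambda^{(j)}=(\alpha_j,-\alpha_j)$ is unitary, so $0\le\alpha_j\le\frac12$. Since $\lambda_1>\frac12$, (13) and (14) give a block $j_0$ of size $d\ge3$ with
$$\lambda_1=\tfrac{d-1}2.$$

Let $\mathsf s$ be the spectral measure of $\mathbf 1$ in the representation $\tau_1$ of $M$. By Steps 3 and 4, this vector is fixed by $A_Q$ and by every $S_j$ with $n_j\ge3$. Hence $\mathsf s$-almost every $\zeta$ has the following components:

- $\zeta^{(j)}=\rho^{(n_j)}$ if $n_j\ne2$;
- $\zeta^{(j)}=(z_j,-z_j)$, with $z_j\in[-\frac12,\frac12]\cup i\mathbb R$, if $n_j=2$.

We have $d\tau_1(Y)\mathbf 1=(1+i)\,d\tau_0(Y)\mathbf 1$. So, for a block of size two, the energy of $\mathbf 1$ in $\tau_1|_{S_j}$ is twice its energy in $\tau_0|_{S_j}$. By (S1) this means
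$$\int\left(\tfrac12-2z_j^2\right)d\mathsf s=2\left(\tfrac12-2\alpha_j^2\right)\le1.$$
Since $\frac12-2z_j^2\ge2(\operatorname{Im}z_j)^2$, we get $\int(\operatorname{Im}z_j)^2\,d\mathsf s\le\frac12$.

The vector $\rho_Q$ takes a constant value $r_j$ on the $j$-th block, and $r_j-r_{j+1}=(n_j+n_{j+1})/2$. If $j$ is the $m$-th block of size two on one side of $j_0$, then $|r_j-r_{j_0}|>2m$. By Chebyshev's inequality,
$$\mathsf s\big\{|\operatorname{Im}z_j|\ge|r_j-r_{j_0}|\text{ for some }j\text{ with }n_j=2\big\}\le2\sum_{m\ge1}\frac1{8m^2}=\frac{\pi^2}{24}<1.$$

By (12) and (S3), the spectral measure of $\varphi_\beta$ is the image of $\mathsf s$ under $\zeta\mapsto\zeta+i\rho_Q$. It is supported in $\Sigma$. So there is $\zeta^*\in\Sigma$ with two properties:

- $d$ of its coordinates form the string $\rho^{(d)}+ir_{j_0}$;
- no other coordinate has imaginary part $r_{j_0}$.

*Step 6: an isolated string is rigid.* Let $\zeta$ be a unitary parameter close to $\zeta^*$. Strings and double strings have constant imaginary part. So, by (S4), the $d$ coordinates of $\zeta$ near $\rho^{(d)}+ir_{j_0}$ form a union of strings and double strings.

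The largest real part among these coordinates is close to $\frac{d-1}2$. A string of length less than $d$ has real parts at most $\frac{d-2}2$. A double string with at most $d$ coordinates has real parts less than $\frac d4$, and $\frac d4<\frac{d-1}2$ because $d\ge3$.

So these coordinates form a single string of length $d$, and one of them has real part exactly $\frac{d-1}2=\lambda_1$. Thus a neighbourhood of $\zeta^*$ in $\Sigma$ lies in $\mathcal E$. ∎

## 7. Proof of Theorem 1, and sharpness

A nonempty relatively open subset of $\Sigma$ has nonzero spectral projection. So Propositions 9 and 10 force $\lambda_1\le\frac12$. Since $\lambda$ is symmetric and non-increasing,
$$\lambda\le\Theta\ \text{ on }\mathfrak a^+,\qquad\|\lambda\|\le\|\Theta\|.$$

Part 4 now follows from $\ell=\|\rho\|^2-\|\lambda\|^2$. Part 3 follows from Lemma 2(2), applied to $\Gamma\backslash G$, together with (S1).

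By (9) and Cauchy–Schwarz,
$$\#\{\gamma\in\Gamma:\|\mu(\gamma)-v\|\le1\}\ll e^{(\rho+\Theta)(v)}\qquad(v\in\mathfrak a^+).\tag{15}$$
Hence $\psi_\Gamma\le\rho+\Theta$.

The simplex $\{v\in\mathfrak a^+:v_1\le1\}$ has vertices $0$ and $v^{(1)},\dots,v^{(n-1)}$. Here $v^{(k)}$ has its first $k$ coordinates equal to $1$ and the others equal to $-k/(n-k)$. One computes
$$\rho(v^{(k)})=\frac{nk}2,\qquad\Theta(v^{(k)})=\frac{\rho(v^{(k)})}{\max(k,n-k)}.$$
Thus $\Theta\le\rho/\lceil n/2\rceil$ on $\mathfrak a^+$, which completes part 1.

On this simplex, $\rho+\Theta$ attains its maximum $n^2/2$ only at $v^{(n-1)}$. Summing (15) over a net in $\{v\in\mathfrak a^+:v_1\le\log T\}$ gives part 2. ∎

The integrability exponent in the table follows from part 3 and $\Theta\le\rho/\lceil n/2\rceil$, because every function in $C_c(\Gamma\backslash G)$ is dominated by a $K$-invariant one.

**Sharpness.** Let $\Gamma_0<\mathrm{SO}(n-1,1)$ be the fundamental group of a closed hyperbolic manifold that contains an embedded totally geodesic hypersurface. Projective bending gives arbitrarily small deformations $\iota:\Gamma_0\to G$ that are discrete, faithful and Zariski dense [JM, Be]. Their images preserve properly convex domains, so they are not lattices.

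The group $\Gamma_0$ has $\asymp e^{(n-2)t}$ elements with $\rho(\mu(\gamma))\le(n-1)t$. The function $\rho\circ\mu$ is subadditive. Cutting geodesics into long pieces therefore gives
$$\rho(\mu(\iota\gamma))\le(1+\varepsilon)\rho(\mu(\gamma))+O(1)$$
for all sufficiently small deformations. Consequently, the least constant $c_n$ such that $\psi_\Gamma\le c_n\rho$ for every Zariski dense discrete non-lattice $\Gamma$ satisfies
$$1-\frac1{n-1}\ \le\ c_n\ \le\ 1+\frac1{\lceil n/2\rceil}.$$

For even $n$, the irreducible but not Zariski dense group $\mathrm{Sp}_n(\mathbb Z)<\mathrm{SL}_n(\mathbb R)$ has growth exactly $\rho+\Theta$ on its limit cone. I do not know whether the term $\Theta$ can be lowered for Zariski dense groups.
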